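\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bq}{\bar q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
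\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Renormalised Robin boundary conditions for a system of killed diffusions with a common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study reflected Brownian particles on the half-line which share a common noise and are killed in a thin boundary layer, at a rate that depends on how many of them are there. Without common noise, such reactions lead to nonlinear Robin conditions. We show that any amount of common noise makes a fixed reaction linear in the limit, with elastic parameter given by its slope at infinity. Nonlinear limits reappear after renormalisation with anomalous exponents. For a class of rates containing all increasing concave ones, we give a necessary and sufficient condition for convergence and classify the limits. Apart from absorption, they are in bijection with finite measures on an interval of powers. Each is the pathwise unique solution of an SPDE whose boundary flux is the corresponding mixture of renormalised powers of the density. No relation between the number of particles and the width of the layer is assumed. For pair interactions, the classical critical exponent $2$ becomes $\pi/\arccos(-\rho^2)$, where $\rho$ is the weight of the common noise.
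\end{abstract}

\noindent\textbf{Keywords---} Particle system, Common noise, Nonlinear Robin boundary, Renormalisation, Default contagion

\section{Introduction}

Take $N$ Brownian particles on $[0,\infty)$, reflected at the origin and observed up to a time $T$. They start independently from a law $\nu_0$ and evolve by
\begin{equation}\label{particles}
X^i_t=X^i_0+\mu t+\rho W^0_t+\bar\rho W^i_t+L^i_t,\qquad \bar\rho=\sqrt{1-\rho^2}.
\end{equation}
Here $W^0,W^1,\dots$ are independent Brownian motions, $L^i$ is the reflection term, $\mu\in\mathbb R$ and $0<\rho<1$.

We kill particles in a layer $[0,\eps]$, where $\eps=\eps_N\to0$. A living particle in the layer is killed at rate $r_N(j)\ge0$ when $j$ other living particles are there. Thus, with independent standard exponential variables $\chi^i$,
\begin{equation}\label{killing}
\tau^i=\inf\Bigl\{t:\int_0^t\one_{X^i_s\le\eps}\;r_N\Bigl(\sum_{j\ne i}\one_{X^j_s\le\eps,\ s<\tau^j}\Bigr)ds>\chi^i\Bigr\}.
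\end{equation}
These times are constructed one death at a time, and the paths $X^i$ continue to be defined afterwards. We are interested in the surviving population and its loss,
\[
\nu^N_t=\frac1N\sum_{i=1}^N\one_{t<\tau^i}\,\delta_{X^i_t},\qquad K^N_t=1-\nu^N_t([0,\infty)).
\]

In a credit portfolio, $X^i$ is the health of a firm, the layer is a zone of distress, and $\tau^i$ is the default time. An increasing $r_N$ expresses contagion: a distressed firm is more likely to fail when others are in distress at the same moment. In a chemical model, $r_N$ describes a reaction at a catalytic wall.

Immediate default at the origin gives the absorbing SPDE of Bush et al.\ \cite{Bush}, studied further in \cite{Ledger,HL}. Hambly, Meier and S{\o}jmark \cite{HMS} considered elastic killing, which corresponds to the constant rate $r_N=\kappa/(2\eps)$, and obtained an SPDE with a noisy linear Robin condition. They interpret this condition through test functions, because the density cannot safely be evaluated at the origin. That device depends on linearity. Once the killing rate depends on the density, one has to say what the boundary value is, and what a nonlinear function of it means. These are the questions we answer.

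\subsection{Summary of the results}

Suppose the total loss rate is $f(v)$, where $v=\nu^N_t([0,\eps])/\eps$ is the density in the layer. Formally, the limiting density solves
\begin{gather}
dV_t=\bigl(\tfrac12\partial_{xx}V_t-\mu\,\partial_xV_t\bigr)dt-\rho\,\partial_xV_t\,dW^0_t,\label{formal}\\
\tfrac12\partial_xV_t(0)=f(V_t(0))+\mu V_t(0)+\rho V_t(0)\dot W^0_t .\label{formalBC}
\end{gather}
In terms of the loss, \eqref{formalBC} reads $dK_t=f(V_t(0))\,dt$.

Our first finding is that this prediction fails for every $\rho\in(0,1)$. The limit is the \emph{linear} equation of \cite{HMS}, with $\kappa=\lim_{v\to\infty}2f(v)/v$ (Theorem \ref{thm:linear}). Saturating reactions become reflecting, and superlinear ones become absorbing.

Secondly, we construct renormalised powers of the boundary value. They are mutually singular random measures in time, which we may write informally as $[V(0)^q](dt)$ (Theorem \ref{thm:trace}). We prove that \eqref{formal} is well posed with the boundary condition
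\begin{equation}\label{mixture}
dK_t=\int[V(0)^q](dt)\,\Lambda(dq),
\end{equation}
for any finite measure $\Lambda$ on an interval $[1,\bq]$ containing $[1,2]$ (Theorem \ref{thm:wp}).

Thirdly, our main result shows that this list is complete (Theorem \ref{thm:class}). Let $\eps_N\to0$ at any speed, and let $r_N$ be any sequence of contagious rates in the sense of Assumption \ref{ass:rates}. Then every limit point of $\nu^N$ is absorbing or solves \eqref{mixture} for exactly one $\Lambda$. Every $\Lambda$ occurs, and an explicit function of $r_N$ decides whether there is convergence and to which limit.

We work with constant coefficients throughout. The interval $[1,\bq]$ is limited by the condition $\zeta(\bq)<2$ on the exponent introduced next, and we make no claim about renormalising higher powers.

\subsection{Making sense of a nonlinear boundary condition}

Let $B=\rho W^0+\bar\rho W$, with $W$ a further independent Brownian motion, and put
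\[
S(x)=\PP\bigl(x+B_t\ge0\text{ for all }t\le1\mid W^0\bigr),\qquad Z_q(x)=\E[S(x)^q].
\]
By time reversal, $S(\eps)$ has the law of the mass in the layer at time $1$, for a driftless reflecting population started at the origin. We will see that $Z_q(\eps)\sim c_q\eps^{\zeta(q)}$, where $\zeta$ is strictly concave and $\zeta(1)=1$. Without common noise one would have $\zeta(q)=q$.

The heuristic picture is as follows. The density in the layer has mean of order one, but at a typical time it tends to zero. The loss takes place at rare times, when the common noise has pressed the population against the boundary and the density is very large. A fixed $f$ is therefore seen only through its behaviour at infinity. Each power $q$ is carried by its own set of rare times and needs its own normalisation. A general reaction selects ranges of densities, and on each range the tail of $S(\eps)$ is locally a power. This produces the mixture \eqref{mixture}.

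\subsection{Literature on reactive and noisy boundaries}

Without common noise, Chen and Fan \cite{CF} derived a quadratic Robin condition from pairwise annihilation near an interface. Fausti and S{\o}jmark \cite{FS} obtained the mean-field limit for a moving boundary whose reactivity depends on a time average of past losses. In both cases the boundary value exists classically. Kim and Ryu \cite{KimRyu} develop a regularity theory for SPDEs with a homogeneous Neumann condition. Gerencs\'er and Hairer \cite{GH} showed that singular SPDEs with spatially rough noise can require boundary counterterms, and can become Dirichlet problems without them. Here the noise is constant in space and the renormalisation is multiplicative.

Singular behaviour at a Brownian boundary, in the linear case, goes back to Burdzy and Nualart \cite{BN}. Mallein and Mi{\l}o\'s \cite{MM} proved that the typical value of $S(x)$ decays with an exponent greater than one. We borrow from them the use of the FKG inequality and of log-concavity for this quantity. The wedge which determines $\zeta(2)$ appears in Ledger's work \cite{Ledger} on the absorbing SPDE. Our construction of additive functionals from their conditional means follows an idea of Dynkin \cite{Dynkin}, and Section \ref{sec:ratio} uses the exponential tilting familiar from sharp large deviations.

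\section{Convergence to an SPDE with renormalised boundary}

\begin{assumption}[Initial condition]
The law $\nu_0$ is a probability measure on $(0,\infty)$ with finite mean.
\end{assumption}

This is in force throughout. The admissible rates are described with the help of the following facts, proved in Section \ref{sec:est}.

\begin{proposition}[Exponents]\label{prop:zeta}
For each $q>0$ we have $Z_q(x)\sim c_qx^{\zeta(q)}$ as $x\downarrow0$, with $0<c_q<\infty$. The function $\zeta$ is strictly increasing and strictly concave, $\zeta(q)/q$ is strictly decreasing, and
\[
\zeta(1)=1,\qquad \zeta(2)=\frac{\pi}{\arccos(-\rho^2)}<2 .
\]
\end{proposition}

Fix any $\bq\ge2$ with $\zeta(\bq)<2$. The choice $\bq=2$ is always allowed.

\begin{assumption}[Contagious rates]\label{ass:rates}
For all $N$ and all $j\ge1$,
\[
0\le j\bigl(r_N(j)-r_N(j-1)\bigr)\le(\bq-1)\,r_N(j).
\]
\end{assumption}

Every nonnegative, nondecreasing, concave $r_N$ qualifies, and so does $r_N(j)=j^{q-1}$ for $1\le q\le\bq$. Nothing is assumed about the dependence on $N$. Writing $\Pi_M$ for a Poisson variable of mean $M$, we define the \emph{effective reaction} $\bar F_N$ by
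\begin{equation}\label{effective}
F_N(m)=m\,\E[r_N(\Pi_{Nm})],\qquad \bar F_N(a)=\E\bigl[F_N(aS(\eps_N))\bigr],\quad 0<a\le1 .
\end{equation}
For a finite measure $\Lambda$ on $[1,\bq]$ and $\delta>0$, let
\[
F^\Lambda_\delta(m)=\int\frac{m_+^q}{Z_q(\delta)}\,\Lambda(dq).
\]

\begin{defn}[Solutions]
Let $W^0$ be a Brownian motion for a filtration $(\cF_t)$. Let $\nu$ be an adapted, weakly continuous process of sub-probability measures on $[0,\infty)$ starting from $\nu_0$, with loss $K_t=1-\nu_t([0,\infty))$. We call $\nu$ a \emph{solution with boundary loss} if $K$ is nondecreasing and
\begin{equation}\label{weak}
\ip{\nu_t}{\varphi}=\ip{\nu_0}{\varphi}+\int_0^t\ip{\nu_s}{\mu\varphi'+\tfrac12\varphi''}ds+\rho\int_0^t\ip{\nu_s}{\varphi'}dW^0_s-\varphi(0)K_t
\end{equation}
for all $\varphi\in C^2_b([0,\infty))$ with $\varphi'(0)=0$. We call it a \emph{$\Lambda$-solution} if, in addition, for every $t\le T$,
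\begin{equation}\label{BC}
K_t=\lim_{\delta\downarrow0}\int_0^tF^\Lambda_\delta\bigl(\nu_s([0,\delta])\bigr)ds\qquad\text{in probability}.
\end{equation}
\end{defn}

\subsection{Well-posedness and classification of the limits}

\begin{theorem}[Well-posedness]\label{thm:wp}
For every finite measure $\Lambda$ on $[1,\bq]$ there is a $\Lambda$-solution $\nu^\Lambda$. It is pathwise unique and adapted to the completed filtration of $W^0$.
\end{theorem}

We write $\nu^N\to\nu$ if $\sup_{t\le T}|\ip{\nu^N_t-\nu_t}{\varphi}|\to0$ in probability for every bounded Lipschitz $\varphi$. The absorbing solution is $\nu^\infty_t=\PP(X^1_t\in\cdot\,,\,t<\theta\mid W^0)$, where $\theta$ is the first time $X^1$ hits zero.

\begin{theorem}[Classification]\label{thm:class}
Let $\eps_N\to0$ and let Assumption \ref{ass:rates} hold. Then $\nu^N$ converges if and only if $\bar F_N(a)$ converges in $[0,\infty]$ for every $a\in(0,1]$. In that case exactly one of the following holds.
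\begin{enumerate}
\item There is a finite measure $\Lambda$ on $[1,\bq]$ with $\bar F_N(a)\to\int a^q\Lambda(dq)$ for all $a$, and $\nu^N\to\nu^\Lambda$.
\item We have $\bar F_N(a)\to\infty$ for all $a$, and $\nu^N\to\nu^\infty$.
\end{enumerate}
Every subsequence of $(\nu^N)$ has a further subsequence of one of these two types. Every $\Lambda$ arises from some choice of $(\eps_N,r_N)$, and the processes $\nu^\Lambda$ and $\nu^\infty$ are all distinct.
\end{theorem}

For pair interactions, $r_N(j)=\lambda\eps_N^{-\beta}j/N$ with $\lambda>0$, we have $\bar F_N(a)=\lambda\eps_N^{-\beta}Z_2(\eps_N)a^2$. This gives an explicit phase diagram.

\begin{corollary}[Pair interactions]
Let $\beta_c=\pi/\arccos(-\rho^2)$. For any $\eps_N\to0$, the limit is reflecting if $\beta<\beta_c$ and absorbing if $\beta>\beta_c$. If $\beta=\beta_c$, it is the unique solution of \eqref{weak} with
\[
K_t=\lambda\lim_{\delta\downarrow0}\delta^{-\beta_c}\int_0^t\nu_s([0,\delta])^2\,ds .
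\]
\end{corollary}

The limit in \eqref{BC} exists whatever the boundary condition. In particular, the next result applies to the elastic SPDE.

\begin{theorem}[Boundary values]\label{thm:trace}
Let $\nu$ be a solution with boundary loss. For each $t\in(0,T]$, almost surely $\nu_t([0,\delta])/\delta\to0$ as $\delta\downarrow0$. For each $\Lambda$, the integrals in \eqref{BC} converge in probability, uniformly in $t$, to a continuous nondecreasing process $A^\Lambda$. Almost surely $dA^\Lambda$ is singular with respect to Lebesgue measure. If $\Lambda\perp\Lambda'$, then almost surely $dA^\Lambda\perp dA^{\Lambda'}$.
\end{theorem}

\subsection{Linear boundary conditions as limiting cases}

For $0\le\kappa<\infty$, the elastic solution is $\E[e^{-\kappa L^1_t}\delta_{X^1_t}\mid W^0]$. This is the limit studied in \cite{HMS}. We take $\kappa=\infty$ to mean $\nu^\infty$. The next theorem does not require Assumption \ref{ass:rates}.

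\begin{theorem}[Linearisation]\label{thm:linear}
Let $f:[0,\infty)\to[0,\infty)$ be continuous, with $f(0)=0$ and $2f(v)/v\to\kappa\in[0,\infty]$ as $v\to\infty$. Let $r_N(j)=\frac N{j+1}f\bigl(\frac{j+1}{N\eps_N}\bigr)$, so that the loss rate is $f(\nu^N_t([0,\eps_N])/\eps_N)$. For any $\eps_N\to0$, $\nu^N$ converges to the elastic solution with parameter $\kappa$.
\end{theorem}

By Girsanov's theorem, $W^0_t+\mu t/\rho$ is a Brownian motion under an equivalent measure, and the other inputs keep their joint law and their independence from it. All our conclusions are invariant under this change. \emph{We therefore take $\mu=0$ from now on.} Constants $c,C$ may change from line to line. They do not depend on $N$, on the width of the layer, or on the time step $h$ used below.

\section{Probabilistic estimates near the boundary}\label{sec:est}

For bounded $U$ on $[0,\infty)$ and every continuous path $W^0$, integration over $W$ defines
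\[
S_t(x,U)=\E\bigl[U(x+B_t);\ x+B_s\ge0\text{ for all }s\le t\mid W^0\bigr].
\]
Thus $S(x)=S_1(x,1)$, which is positive for $x>0$. Let $\cU$ be the set of functions $U_\pi(y)=\pi([0,y])$, where $\pi$ is a difference of two sub-probability measures on $[0,\infty)$. Scaling and the Markov property give
\begin{equation}\label{scaling}
S_t(x,U)\overset{d}{=}S_1\bigl(x/\sqrt t,\,U(\sqrt t\,\cdot)\bigr),\qquad S_{t+u}(x,U)=S_t\bigl(x,S'_u(\cdot,U)\bigr),
\end{equation}
where $S'$ is the independent copy built from the increments after time $t$. Note that $S'_u(\cdot,U)\in\cU$ if $U\in\cU$.

\subsection{Tilted laws and the exponent}

Let $\eta_x$ be the law of $x+B_1$ given $W^0$ and survival up to time $1$, so that $S_1(x,U)=S(x)\ip{\eta_x}{U}$. Let $\Q^q_x$ be the law under which $W^0$ has density $S(x)^q/Z_q(x)$ and, given $W^0$, the path $W$ is conditioned on survival.

\begin{lemma}[Monotonicity]\label{lem:mono}
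Let $q,x,x'>0$.
\begin{enumerate}
\item For $t\le1$ and nondecreasing $\varphi\ge0$, we have $\Q^q_x[\varphi(B_t)]\ge\E[\varphi(B_t)]$.
\item If $\Psi$ is bounded and $1$-Lipschitz for the $1$-Wasserstein distance, then
\[
\bigl|\Q^q_x[\Psi(\eta_x)]-\Q^q_{x'}[\Psi(\eta_{x'})]\bigr|\le2|x-x'|.
\]
\item For each $R\ge1$, $\Q^q_x[e^{RB_1}]$ is bounded over $x\le1$ and $1\le q\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Increasing functionals of a Brownian path are positively correlated \cite{Barbato}. Applying this first to $W$ and then to $W^0$ gives (i).

For the rest, recall that $g\ge0$ on $\mathbb R^d$ is MTP$_2$ if $g(z\vee z')g(z\wedge z')\ge g(z)g(z')$. This property is preserved by products, positive powers and integration over some of the variables. If $g(a,z)$ is MTP$_2$, the law proportional to $g(a,z)dz$ is stochastically increasing in $a$; see \cite{KR}.

Set $w_k=a-\rho W^0_{k/n}$ and $y_k=b+\bar\rho W_{k/n}$, and replace survival by the event $\{y_k\ge w_k,\ 1\le k\le n\}$. Its indicator is MTP$_2$, as are the two Gaussian densities, jointly with their starting points. Hence the law of $y$ given $w$ and survival increases with $(b,w)$. The survival probability $p(b,w)$ is also MTP$_2$, so the law of $w$ tilted by $p(b,w)^q$ increases with $(a,b)$. It follows that the tilted marginal law of $y$ increases with $(a,b)$ too.

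Let $d=x'-x\ge0$. Then $(0,x)\le(0,x')\le(d,x+d)$, and the last system is the first one translated by $d$. So the laws of $w_n$ and $y_n$ for $(0,x')$ lie stochastically between those for $(0,x)$ and their translates by $d$. Couple the tilted paths for $(0,x)$ and $(0,x')$ so that $w\le w'$. The conditional laws of $y_n$ and $y'_n$ are then ordered. The Wasserstein distance between the conditional laws of $y_n-w_n$ and $y'_n-w'_n$ is therefore at most $w'_n-w_n$ plus the difference of the conditional means of $y'_n$ and $y_n$. Its expectation is at most $2d$, which is (ii).

For $x'=1$ and $1\le q\le R$, the tilted law of $(w,y)$ has density at most $1/Z_R(1)$. The stochastic bounds and the Cauchy--Schwarz inequality then give (iii). Finally let $n\to\infty$ along powers of $2$, so that the discrete survival events decrease to the continuous one.
\end{proof}

\begin{lemma}[Entrance from the boundary]\label{lem:entrance}
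For each $q>0$ there is a random atomless probability measure $\eta^q$, with law continuous in $q$, such that $\eta_{x_n}$ under $\Q^{q_n}_{x_n}$ converges in law to $\eta^q$ whenever $x_n\to0$ and $q_n\to q$. Moreover $Z_q(x)\sim c_qx^{\zeta(q)}$ for some $\zeta(q)\ge0$ and $0<c_q<\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:mono}(ii), the laws of $\eta_x$ are Cauchy in the bounded Lipschitz metric as $x\to0$, uniformly in $q$. For fixed $x$ they are continuous in $q$. This gives the convergence and the continuity.

For $1\le s\le4$ put $U'=S'_{s-1}(\cdot,1)$, a random distribution function. By \eqref{scaling},
\begin{equation}\label{ratioZ}
Z_q(x/\sqrt s)/Z_q(x)=\E'\,\Q^q_x\bigl[\ip{\eta_x}{U'}^q\bigr].
\end{equation}
The variable $\ip{\eta_x}{U'}$ lies in $[0,1]$. By Lemma \ref{lem:mono}(i), its mean is at least $\PP(B\ge0\text{ on }[1,4])$. So \eqref{ratioZ} is bounded below by some $c>0$.

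Dropping the survival constraint on $[1/2,1]$ shows that $\eta_x$ has density at most $CR_x$, where $R_x=S_{1/2}(x,1)/S(x)$. We have $\Q^q_x[R_x^q]=Z_q(\sqrt2x)/Z_q(x)\le C$. Hence $\eta^q$ almost surely has a bounded density.

For a distribution function $U$ and $\gamma\in(0,1)$, let $U_\gamma(y)=\gamma^{-1}\int_y^{y+\gamma}U$. This function is $\gamma^{-1}$-Lipschitz, and $\|U-U_\gamma\|_{L^1}\le\gamma$. The functional $(\ip{\eta}{U_\gamma}\vee\gamma)^q$ is thus $C\gamma^{-2}$-Lipschitz, and at $\eta_x$ it differs from $\ip{\eta_x}{U}^q$ by at most $C(\gamma R_x)^{q\wedge1}$. Take $\gamma=x^{1/3}$ and use Lemma \ref{lem:mono}(ii) for all $x'\le x$. We find that \eqref{ratioZ} equals $\lambda(s)+O(x^b)$, uniformly in $s$, where $b=(q\wedge1)/3$ and $\lambda\ge c$.

The function $\lambda$ is nonincreasing and multiplicative, so $\lambda(s)=s^{-\zeta(q)/2}$ with $\zeta(q)\ge0$. The oscillation of $\log(x^{-\zeta(q)}Z_q(x))$ over $[x/2,x]$ is then $O(x^b)$. Summing over dyadic scales shows that this function has a finite limit.
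\end{proof}

In the limit, Lemma \ref{lem:mono} gives, for all $z\ge0$ and $R\ge1$,
\begin{equation}\label{etabounds}
\E[\eta^q([z,\infty))]\ge\PP(B_1\ge z),\qquad \sup_{1\le q\le R}\E\int e^{Ry}\eta^q(dy)<\infty .
\end{equation}
The next estimate is the source of the anomalous scaling.

\begin{lemma}[Fluctuations]\label{lem:var}
For $q$ in a compact subset of $(0,\infty)$ and small $x$, the variance of $\ell=\log S(x)$ under $\Q=\Q^q_x$ is at least $c\log(1/x)$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector of $L^2(0,1)$ and write $W(e)=\int e\,dW$. A prime denotes the derivative with respect to $W^0$ in the direction $\int_0^\cdot e$. Shifting $W^0$ is the same as shifting $W$ by $\beta=\rho/\bar\rho$ times as much. The Cameron--Martin formula for $W$ therefore shows that $\ell$ is smooth in this direction, with
\[
\ell'=\beta\,\Q[W(e)\mid W^0],\qquad \ell''=\beta^2\bigl(\operatorname{Var}_\Q(W(e)\mid W^0)-1\bigr)\ge-\beta^2 .
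\]
Put $\Xi=W^0(e)-q\ell'$. Gaussian integration by parts gives $\Q[G\,\Xi]=\Q[G']$ for $G=1,\ell,\Xi$. All terms are integrable, since $|\ell'|^2+|\ell''|\le C(1+|\ell|)$ and the weight is $e^{q\ell}$ with $\ell\le0$. Thus $\Q[\Xi]=0$ and $\Q[\Xi^2]\le1+q\beta^2$, and
\[
\Q[\ell']=\Q[\ell\,\Xi]\le\sqrt{(1+q\beta^2)\operatorname{Var}_\Q(\ell)},\qquad \Q[B(e)]=(\rho q+\bar\rho/\beta)\,\Q[\ell'].
\]
Choose $e$ proportional to $(t\vee x)^{-1/2}-1$, whose squared norm is at most $1+\log(1/x)$. Its Wiener integral against $B$ is $\frac12\int_x^1B_tt^{-3/2}dt$. Since $B_t\ge-x$ under $\Q$, Lemma \ref{lem:mono}(i) gives $\Q[B_t]\ge\sqrt{t/(2\pi)}-x$. Hence $\Q[B(e)]\ge c\sqrt{\log(1/x)}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zeta}]
Lemma \ref{lem:var} says that $\partial_q^2\log Z_q(x)\ge c\log(1/x)$, locally uniformly in $q$. Dividing by $\log(1/x)$ shows that $\zeta$ is strictly concave. It is also nonnegative and nondecreasing on $(0,\infty)$, and the two strict monotonicity statements follow. The reflection principle gives $Z_1(x)\sim\sqrt{2/\pi}\,x$.

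Finally, $Z_2(x)$ is the probability that two Brownian motions with correlation $\rho^2$, started at $1$, stay positive up to time $x^{-2}$. A linear map turns this into survival of a planar Brownian motion in a wedge of angle $\omega=\arccos(-\rho^2)$. The exit time has a finite $p$-th moment exactly when $p<\pi/(2\omega)$ \cite{Spitzer}. So $\zeta(2)=\pi/\omega$.
\end{proof}

\subsection{Reduction of general reactions to powers}\label{sec:ratio}

By Lemma \ref{lem:entrance} and \eqref{scaling}, for $U\in\cU$ and $u>0$,
\begin{equation}\label{phi}
\phi^q_u(U):=\lim_{x\downarrow0}\frac{\E[S_u(x,U)_+^q]}{Z_q(x)}=u^{-\zeta(q)/2}\,\E\bigl[\ip{\eta^q}{U(\sqrt u\,\cdot)}_+^q\bigr].
\end{equation}
The Markov property gives $\phi^q_{t+u}(U)=\E[\phi^q_t(S_u(\cdot,U))]$.

Let $\cR$ be the set of functions $F\ge0$ which vanish on $(-\infty,0]$ and for which $F(m)/m$ is nondecreasing and $F(m)/m^{\bq}$ is nonincreasing on $(0,\infty)$. They are locally Lipschitz, with $F\le mF'\le\bq F$ almost everywhere. Both $F^\Lambda_\delta$ and, by Lemma \ref{lem:poisson}, $F_N$ belong to $\cR$.

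\begin{proposition}[Ratio limit theorem]\label{prop:ratio}
Let $F_n\in\cR\setminus\{0\}$ and $x_n\to0$. Along a subsequence, there is a probability measure $\Theta$ on $[1,\bq]$ such that
\[
\frac{\E[F_n(S_1(x_n,U))]}{\E[F_n(S(x_n))]}\longrightarrow\int\phi^q_1(U)\,\Theta(dq),\qquad\text{uniformly in }U\in\cU .
\]
\end{proposition}

\begin{proof}
We use three facts about log-concavity. Wiener measure is log-concave \cite{Borell}. A log-concave density on $\mathbb R$ with mean $0$ and variance $1$ is at most $Ce^{-c|v|}$, and at least $c$ on $[-c,c]$, with universal constants \cite{LV}. If log-concave densities converge weakly to a density, they converge pointwise in the interior of its support \cite{CS}.

\emph{Step 1: a local limit.} Consider functionals of a finite measure of the form
\begin{equation}\label{orthant}
\Psi(\xi)=\min_{0\le i\le k}a_i\,\xi([z_i,\infty)),\qquad a_i>0,\quad z_i\ge0,\quad a_0=1,\quad z_0=0 .
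\end{equation}
Set $H^\Psi_x(y)=\PP(S(x)\Psi(\eta_x)>e^y)$ and $H_x(y)=\PP(S(x)>e^y)$. Each $S_1(x,\one_{[z,\infty)})$ is the Wiener measure of a section of a convex set, so it is log-concave in $W^0$. A minimum of log-concave functions is log-concave, so the same holds for $S(x)\Psi(\eta_x)$. Applying log-concavity of Wiener measure to its level sets, we see that $H^\Psi_x$ and $H_x$ are log-concave in $y$.

Let $\Gamma_x(q)=\log(Z_q(x)/q)$. The probability measure
\[
\vartheta^q_x(dy)=e^{qy-\Gamma_x(q)}H_x(y)\,dy
\]
has mean $\Gamma'_x(q)$ and variance $\Gamma''_x(q)$. By Lemma \ref{lem:var}, $\Gamma''_x\to\infty$ locally uniformly as $x\to0$. We claim that
\begin{equation}\label{local}
\frac{H^\Psi_x(\Gamma'_x(q))}{H_x(\Gamma'_x(q))}\longrightarrow\E[\Psi(\eta^q)^q]\quad\text{as }x\to0,\text{ locally uniformly in }q>0 .
\end{equation}
Take any $x'_n\to0$ and $q_n\to q$, and drop $x'_n$ from the notation. Put $y_n=\Gamma'(q_n)$, $s_n^2=\Gamma''(q_n)$ and
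\[
g^\Psi_n(v)=s_n\,e^{q_n(y_n+s_nv)-\Gamma(q_n)}H^\Psi(y_n+s_nv).
\]
Define $g_n$ in the same way from $H$. Then $g_n$ is a log-concave density with mean $0$ and variance $1$. Along a subsequence it converges to such a density $g$, and its Laplace transform converges near zero. With $q'_n=q_n+t/s_n$, direct integration gives
\[
\int e^{tv}g^\Psi_n(v)\,dv=\Q^{q'_n}\bigl[\Psi(\eta)^{q'_n}\bigr]\int e^{tv}g_n(v)\,dv .
\]
Since $s_n\to\infty$, we have $q'_n\to q$. By Lemma \ref{lem:entrance}, the first factor on the right tends to $b=\E[\Psi(\eta^q)^q]$, which is positive by \eqref{etabounds}. Hence $g^\Psi_n\to bg$ weakly. By log-concavity, $g^\Psi_n(0)\to bg(0)$ and $g_n(0)\to g(0)>0$. The limit $b$ of the ratio does not depend on the subsequence and is continuous in $q$, which proves \eqref{local}.

\emph{Step 2: a random level.} Let $Y_n$ have the law
\[
\vartheta_n(dy)=\frac{e^yF_n'(e^y)H_{x_n}(y)\,dy}{\E[F_n(S(x_n))]} .
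\]
This is at most $\bq$ times the probability measure proportional to $F_n(e^y)H_{x_n}(y)dy$. The latter has a nondecreasing density with respect to $\vartheta^1_{x_n}$ and a nonincreasing density with respect to $\vartheta^{\bq}_{x_n}$. It therefore lies stochastically between them. For $0<\gamma<1$ and $\Gamma=\Gamma_{x_n}$, Chernoff's bound gives
\[
\vartheta^{\bq}_{x_n}\bigl(y>\Gamma'(\bq+\gamma)\bigr)\le\exp\bigl(\Gamma(\bq+\gamma)-\Gamma(\bq)-\gamma\Gamma'(\bq+\gamma)\bigr)\to0,
\]
because $\Gamma''\to\infty$. Likewise $\vartheta^1_{x_n}(y<\Gamma'(1-\gamma))\to0$. So, with probability tending to one, $Y_n=\Gamma'(Q_n)$ for some $Q_n\in[1-\gamma,\bq+\gamma]$. Along a subsequence, the law of $Q_n$ converges to a probability measure $\Theta$ on $[1,\bq]$.

\emph{Step 3: general test functions.} Given $Y_n$, sample $W^0$ conditionally on $S(x_n)>e^{Y_n}$, and put $\xi_n=e^{-Y_n}S(x_n)\eta_{x_n}$. For $\Psi$ as in \eqref{orthant}, and also for $\Psi=\ip{\cdot}{U}$, we have $\Psi(\eta_{x_n})\le1$. Hence
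\begin{equation}\label{level}
\PP(\Psi(\xi_n)>1)=\int\frac{H^\Psi_{x_n}}{H_{x_n}}\,d\vartheta_n=\frac{\E[F_n(S(x_n)\Psi(\eta_{x_n}))]}{\E[F_n(S(x_n))]} .
\end{equation}
Let $\xi=e^{E/q}\eta^q$, where $q$ has law $\Theta$ and $E$ is an independent standard exponential variable. For the same $\Psi$, we have $\PP(\Psi(\xi)>1)=\int\E[\Psi(\eta^q)_+^q]\Theta(dq)$.

By \eqref{local} and Step 2, $\PP(\Psi(\xi_n)>1)\to\PP(\Psi(\xi)>1)$ for all $\Psi$ in \eqref{orthant}. The term $i=0$ imposes no constraint, as the total masses exceed $1$. So these are all the upper orthant probabilities of the process $z\mapsto\xi_n([z,\infty))$, and its finite-dimensional laws converge. These processes and their limit are continuous and monotone, and vanish at infinity. The convergence in law therefore holds for the uniform norm.

Now $\ip{\xi}{U_\pi}=\int\xi([z,\infty))\pi(dz)$ is $2$-Lipschitz for that norm. Also $\PP(|\ip{\xi}{U}-1|\le\gamma)\le C\gamma$ for all $U$, because $E/q$ has a bounded density. Thus $\PP(\ip{\xi_n}{U}>1)\to\PP(\ip{\xi}{U}>1)$ uniformly on $\cU$, and \eqref{level} completes the proof.
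\end{proof}

Fix $0<\alpha<1-\zeta(\bq)/2$. For a finite measure $\Lambda$ on $[1,\bq]$, define
\[
\Phi_h(\pi)=\Phi^\Lambda_h(\pi)=\int_0^h\!\!\int\phi^q_u(U_\pi)\,\Lambda(dq)\,du .
\]
This is the expected loss over a time $h$, starting from $\pi$, when depletion is ignored.

\begin{corollary}[Boundary estimates]\label{cor:key}\leavevmode
\begin{enumerate}
\item For all $F\in\cR$, $x>0$ and $0<u\le T$, we have $\E[F(S_u(x,1))]\le Cu^{\alpha-1}\E[F(S(x))]$.
\item Let $F_n\in\cR$ and $x_n\to0$, and suppose that $\E[F_n(aS(x_n))]$ has a finite limit for each $a\in(0,1]$. Then the limit is $\int a^q\Lambda(dq)$ for a unique finite measure $\Lambda$ on $[1,\bq]$. For each $h\le T$,
\[
\int_0^h\E[F_n(S_u(x_n,U_\pi))]\,du\to\Phi_h(\pi),\qquad\text{uniformly over }U_\pi\in\cU .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) By Proposition \ref{prop:ratio} and \eqref{scaling}, any limit point of $\E[F(S(x/2))]/\E[F(S(x))]$ as $x\to0$, with $F\ne0$ allowed to vary, has the form
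\[
\int\phi^q_4(1)\,\Theta(dq)=\int2^{-\zeta(q)}\Theta(dq)>2^{2\alpha-2}.
\]
So there is an $x_0>0$ such that the ratio is at least $2^{2\alpha-2}$ for all $F$ and all $x\le x_0$. For $x\ge x_0/2$ we have $F(1)Z_{\bq}(x_0/2)\le\E[F(S(x))]\le F(1)$. Iteration gives
\[
\E[F(S(x'))]\le C(x'/x)^{2-2\alpha}\,\E[F(S(x))]\qquad\text{for }x\le x'.
\]
Take $x'=x/\sqrt u$ if $u\le1$, and use monotonicity if $u>1$.

(ii) Fix $t\le1\wedge T$. By (i), $\E[F_n(S_t(x_n,1))]$ is bounded. By Proposition \ref{prop:ratio} and scaling, every subsequence has a further subsequence along which
\[
\E[F_n(S_t(x_n,U))]\to\int\phi^q_t(U)\,\Lambda(dq)\quad\text{uniformly on }\cU,
\]
for some finite $\Lambda$. The Markov property extends this to all times $u\ge t$, with the same $\Lambda$. Taking $u=1$ and $U\equiv a$ identifies $\int a^q\Lambda(dq)$ with the given limit. By uniqueness of Laplace transforms, $\Lambda$ depends neither on the subsequence nor on $t$. So the uniform convergence holds for each $u>0$, and (i) allows us to integrate it.
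\end{proof}

\section{Renormalised boundary values}\label{sec:trace}

\subsection{Evolution with a prescribed loss}

The reflected path started from $x$ at time $s$ is
\[
X^{s,x}_t=(x+B_t-B_s)\vee\max_{s\le u\le t}(B_t-B_u).
\]
Let $P_{s,t}(x,\cdot)$ be its law for fixed $W^0$. For every path $W^0$, these kernels are weakly continuous in $(s,t,x)$ and satisfy $P_{s,u}P_{u,t}=P_{s,t}$. Reading the event $X^{s,x}_t\le\delta$ backwards from time $t$ gives the classical duality
\begin{equation}\label{dual}
(\pi P_{s,t})([0,\delta])=\check S_{t-s}(\delta,U_\pi),
\end{equation}
where $\check S$ is built from the Brownian motion $W^0_{t-\cdot}-W^0_t$.

Let $\cK$ be the set of adapted, c\`adl\`ag, nondecreasing processes with $K_0=0$ and $K_T\le1$. For $K\in\cK$ define the signed measures
\[
\nu_t[K]=\nu_0P_{0,t}-\int_{(0,t]}P_{s,t}(0,\cdot)\,dK_s .
\]

\begin{lemma}[Duhamel formula]\label{lem:duhamel}
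If $K\in\cK$ is continuous, then $\nu[K]$ is weakly continuous and satisfies \eqref{weak}. Any solution with boundary loss $K$ equals $\nu[K]$.
\end{lemma}

\begin{proof}
Let $\varphi'(0)=0$. It\^o's formula and integration over $W$ give, for any stopping time $s$,
\[
P_{s,t}\varphi=\varphi+\tfrac12\int_s^tP_{s,u}\varphi''\,du+\rho\int_s^tP_{s,u}\varphi'\,dW^0_u .
\]
Write integrals against $dK$ as integrals over $a\in(0,1)$ at the stopping times $\inf\{s:K_s\ge a\}$. The stochastic Fubini theorem then gives \eqref{weak}. Continuity follows from that of the kernels.

Conversely, $\Delta=\nu-\nu[K]$ has total mass zero and solves \eqref{weak} with zero initial value and no loss term. The expected first moment of $|\Delta_t|$ is bounded. For $\nu[K]$ this is immediate, and for $\nu$ it follows by testing with $n\tanh(\sqrt{1+x^2}/n)$. So the bounded function $D_t(x)=\Delta_t((x,\infty))$ satisfies $I:=\E\int_0^T\|D_t\|_{L^2}^2dt<\infty$.

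Let $\mathsf S_t(\omega)$ and $\mathsf C_t(\omega)$ be the sine and cosine transforms of $D_t$ at frequency $\omega>0$. The test function $-\cos(\omega x)/\omega$ gives
\[
d\mathsf S_t=-\tfrac12\omega^2\mathsf S_t\,dt+\rho\,\omega\,\mathsf C_t\,dW^0_t .
\]
It\^o's formula for $\mathsf S^2$ yields $\E\int_0^T\mathsf S_t^2dt\le\rho^2\E\int_0^T\mathsf C_t^2dt$. Integrating over $\omega$ and using Plancherel's theorem, we get $I\le\rho^2I$. Hence $\Delta=0$.
\end{proof}

\subsection{Construction of the boundary values}

Write $\|Y\|=\E\sup_{t\le T}|Y_t|$. We use time steps $h=T/n$ and $t_k=kh$, and put $\Delta_kY=Y_{t_{k+1}}-Y_{t_k}$.

\begin{lemma}[Blocks]\label{lem:block}
Let $A_t=\int_0^ta_s\,ds$, where $a\ge0$ is progressive and $\E[a_t\mid\cF_s]\le C(t-s)^{\alpha-1}$ for $s<t$. Then
\[
\Bigl\|A-\sum_{t_{k+1}\le\,\cdot}\E[\Delta_kA\mid\cF_{t_k}]\Bigr\|\le Ch^{\alpha/2}.
\]
\end{lemma}

\begin{proof}
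We have
\[
\E[(\Delta_kA)^2]=2\,\E\int_{t_k}^{t_{k+1}}a_s\int_s^{t_{k+1}}a_t\,dt\,ds\le Ch^\alpha\,\E[\Delta_kA].
\]
So $\sum_k\E[(\Delta_kA)^2]\le Ch^\alpha$. At grid times the difference is a martingale, and Doob's inequality applies. Between grid times it changes by at most $(\sum_k(\Delta_kA)^2)^{1/2}$.
\end{proof}

Fix $\Lambda$. For $\delta>0$ abbreviate
\[
F=F^\Lambda_\delta,\quad g(m)=F(m)/m,\quad p_{s,t}=P_{s,t}(0,[0,\delta]),\quad m_t=\nu_t[K]([0,\delta]),
\]
and set $A^\delta_t(K)=\int_0^tF(m_s)\,ds$. The flow is monotone, so $p_{s,t}$ is nondecreasing in $s$. We will use repeatedly that
\begin{equation}\label{dom}
m_t\le p_{0,t}\le p_{s,t},\qquad |F(a)-F(b)|\le\bq\,g(p_{0,t})\,|a-b|\quad\text{for }a,b\le p_{0,t}.
\end{equation}

Since $\E[F(aS(\delta))]=\int a^q\Lambda(dq)$, Corollary \ref{cor:key} applies to $F^\Lambda_\delta$. By \eqref{dual}, we have $\E[F(p_{s,s+u})\mid\cF_s]\le Cu^{\alpha-1}$ for every stopping time $s$. The time change used in Lemma \ref{lem:duhamel} then gives
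\begin{equation}\label{kato}
\E\int_0^T\!\!\int_{(0,t]}w(s,t)F(p_{s,t})\,dY_s\,dt\le C\,\E\int_0^T\!\!\int_{(0,t]}w(s,t)(t-s)^{\alpha-1}dY_s\,dt
\end{equation}
for adapted nondecreasing $Y$ and deterministic $w\ge0$. Finally, let $\Sigma^h_t(\nu)=\sum_{t_{k+1}\le t}\Phi_h(\nu_{t_k})$.

\begin{proposition}\label{prop:trace}
For each $K\in\cK$ there is a continuous nondecreasing process $A(K)=A^\Lambda(K)$ with $\|A^\delta(K)-A(K)\|\to0$ as $\delta\to0$. Uniformly in $K$,
\[
\|A(K)-\Sigma^h(\nu[K])\|\le Ch^{\alpha/2}.
\]
\end{proposition}

\begin{proof}
By \eqref{dom}, Lemma \ref{lem:block} applies to $A^\delta(K)$, uniformly in $\delta$ and $K$. For $t_k<t\le t_{k+1}$, ignore the loss since $t_k$ and set
\[
\hat m_t=(\nu_{t_k}[K]P_{t_k,t})([0,\delta])=m_t+\int_{(t_k,t]}p_{s,t}\,dK_s .
\]
We still have $\hat m_t\le p_{0,t}$, so
\[
0\le F(\hat m_t)-F(m_t)\le\bq\int_{(t_k,t]}F(p_{s,t})\,dK_s .
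\]
By \eqref{kato}, the integral of this difference over $[0,T]$ has mean at most $Ch^\alpha$. By \eqref{dual} and Corollary \ref{cor:key}(ii), $\E[\int_{t_k}^{t_{k+1}}F(\hat m_t)dt\mid\cF_{t_k}]$ converges uniformly to $\Phi_h(\nu_{t_k}[K])$. Hence
\[
\limsup_{\delta\to0}\|A^\delta(K)-\Sigma^h(\nu[K])\|\le Ch^{\alpha/2}.
\]
As $h$ is arbitrarily small, $A^\delta(K)$ is Cauchy, and both claims follow.
\end{proof}

\subsection{Singularity}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Existence follows from Lemma \ref{lem:duhamel} and Proposition \ref{prop:trace}. Fix $s>0$ and let $\pi_s=P_{0,s}(0,\cdot)$. We have $\E[\pi_s([0,y])^{1/2}]=Z_{1/2}(y/\sqrt s)$ and $\zeta(1/2)>1/2$. Summing over dyadic $y$, we find a constant $\gamma>0$ and a finite random variable $R_s$ such that
\[
\nu_s([0,y])\le\pi_s([0,y])\le R_s\,y^{1+\gamma}\qquad\text{for all }y>0 .
\]
This proves the first assertion.

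Put $M=\sum_{j\ge1}e^{-j}\pi_s([0,j\sqrt h])$, so that $\pi_s([0,y\sqrt h])\le e^{y+1}M$. By \eqref{dom}, \eqref{phi} and \eqref{etabounds},
\begin{equation}\label{condbound}
\E[A^\Lambda_{s+h}-A^\Lambda_s\mid\cF_s]\le\Phi^\Lambda_h(\pi_s)\le C\int h^{1-\zeta(q)/2}M^q\,\Lambda(dq).
\end{equation}
Since $M\le CR_sh^{(1+\gamma)/2}$ and $\zeta(q)\le q$, the right side is almost surely $o(h)$. So the difference quotient of $A^\Lambda$ at each fixed $s$ tends to zero in probability. By Fubini's theorem, the derivative of $A^\Lambda$ almost surely vanishes almost everywhere.

For mutual singularity, note that $A^\Lambda$ is additive in $\Lambda$, with $\E[A^\Lambda_T]\le C\Lambda([1,\bq])$. By inner regularity and subdivision, we may assume that the supports of $\Lambda$ and $\Lambda'$ lie strictly on opposite sides of some $q_0$. Strict concavity gives $b$ and $\gamma'>0$ such that, on both supports,
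\[
\zeta(q)\le\zeta(q_0)+b(q-q_0)-2\gamma' .
\]
According to whether $M\le h^{b/2}$ or not, the inequality $M^{q-q_0}\le h^{b(q-q_0)/2}$ holds for all $q>q_0$ or for all $q<q_0$. So for $h\le1$, the smaller of the two bounds \eqref{condbound} is at most $Ch^{1+\gamma'-\zeta(q_0)/2}M^{q_0}$. Minkowski's inequality gives $\E[M^{q_0}]\le C(h/s)^{\zeta(q_0)/2}$. Summing over blocks, and treating the first one separately,
\[
\E\bigl[(dA^\Lambda\wedge dA^{\Lambda'})([0,T])\bigr]\le Ch^\alpha+Ch^{\gamma'}\sum_{1\le k<n}h\,t_k^{-\zeta(q_0)/2}.
\]
This tends to zero with $h$, because $\zeta(q_0)<2$.
\end{proof}

\section{Stability and uniqueness for the SPDE}

By Lemma \ref{lem:duhamel}, the boundary condition \eqref{BC} is the equation $K=A(K)$. We show that approximate solutions of this equation are close to each other.

\begin{proposition}[Stability]\label{prop:stab}
For all $K,\tilde K\in\cK$,
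\begin{align*}
\|A(K)-A(\tilde K)\|&\le C\|K-\tilde K\|^\alpha,\\
\|K-\tilde K\|&\le C\bigl(\|K-A(K)\|+\|\tilde K-A(\tilde K)\|\bigr)^\alpha .
\end{align*}
\end{proposition}

\begin{proof}
Fix $\delta$. For $\beta\ge0$ and an adapted process $Y$ of finite variation with $Y_0=0$, let
\[
\cV_\beta(Y)=\E\int_0^Te^{-\beta t}|dY_t|,\qquad
\cN_\beta(Y)=\E\int_0^Te^{-\beta t}g(p_{0,t})\Bigl|\int_{(0,t]}p_{s,t}\,dY_s\Bigr|\,dt .
\]
As $g(p_{0,t})p_{s,t}\le F(p_{s,t})$, the estimate \eqref{kato} gives
\begin{equation}\label{N1}
\cN_\beta(Y)\le C\beta^{-\alpha}\cV_\beta(Y),\qquad\beta>0 .
\end{equation}
Next, $s\mapsto p_{s,t}$ is nonnegative and nondecreasing. Hence, for any $h>0$ and $t>h$,
\[
\Bigl|\int_{(0,t-h]}p_{s,t}\,dY_s\Bigr|\le2\,p_{t-h,t}\sup_{s\le t-h}|Y_s| .
\]
The variable $p_{t-h,t}$ is independent of this supremum. Using \eqref{kato} for the remaining times $s>t-h$, we get $\cN_0(Y)\le C(h^{\alpha-1}\|Y\|+h^\alpha\cV_0(Y))$. The choice $h=\|Y\|$ gives
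\begin{equation}\label{N2}
\cN_0(Y)\le C\bigl(1+\cV_0(Y)\bigr)\|Y\|^\alpha .
\end{equation}

Let $J=A^\delta(K)-A^\delta(\tilde K)$. By \eqref{dom}, $\cV_\beta(J)\le\bq\,\cN_\beta(K-\tilde K)$. With $\beta=0$, \eqref{N2} gives $\|J\|\le C\|K-\tilde K\|^\alpha$.

Now write $K-\tilde K=J+E$, where $\cV_0(J)$ and $\cV_0(E)$ are bounded by a constant. By \eqref{N1} and \eqref{N2},
\[
\cV_\beta(J)\le C\beta^{-\alpha}\cV_\beta(J)+C\|E\|^\alpha .
\]
Taking $\beta$ large yields $\|J\|\le C\|E\|^\alpha$, and so $\|K-\tilde K\|\le C\|E\|^\alpha$. No constant depends on $\delta$, and we let $\delta\to0$.
\end{proof}

Two $\Lambda$-solutions on the same filtered space therefore have the same loss. By Lemma \ref{lem:duhamel} they coincide, which is the uniqueness in Theorem \ref{thm:wp}.

\section{Convergence of the empirical measures}\label{sec:conv}

We realise all the systems on one space. Let $\cG_t$ be generated by all the $X^i_0$ and $\chi^i$, and by all the Brownian motions up to time $t$. Then $K^N\in\cK$ for this filtration.

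It is useful to separate the killing from the functional that we observe. In this section and the next, the particles are killed according to \eqref{killing} at \emph{arbitrary} nonnegative rates. The symbol $r_N$ denotes a sequence of \emph{reference rates}, which satisfy Assumption \ref{ass:rates} and $\bar F_N(a)\to\int a^q\Lambda(dq)$. Set
\[
G_N(j)=\frac jN\,r_N(j-1),\quad G_N(0)=0,\qquad A^N_t=\int_0^tG_N\bigl(N\nu^N_s([0,\eps])\bigr)ds .
\]
When the killing rates are $r_N$, the process $K^N-A^N$ is a martingale for the natural filtration of the system. It has at most $N$ jumps, each of size $1/N$, so $\|K^N-A^N\|\le2N^{-1/2}$. This last bound does not use Assumption \ref{ass:rates}.

\subsection{The boundary term of the particle system}

\begin{lemma}\label{lem:lln}
Fix $t$ and $h$. Then $\E|\ip{\nu^N_t-\nu_t[K^N]}{\varphi}|\to0$ for bounded Lipschitz $\varphi$, and $\E|\Phi_h(\nu^N_t)-\Phi_h(\nu_t[K^N])|\to0$.
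\end{lemma}

\begin{proof}
Let $R^i$ be the reflected path driven by the noise of particle $i$ and started from $0$ at time $\tau^i$. Then $0\le X^i_t-R^i_t\le\eps$ for $t\ge\tau^i$. So the distribution functions of $\nu^N_t$ and of
\[
\tilde\nu_t=\frac1N\sum_i\bigl(\delta_{X^i_t}-\one_{\tau^i\le t}\,\delta_{R^i_t}\bigr)
\]
are within $\eps$ in $L^1$. For bounded measurable $\varphi$,
\begin{align*}
\ip{\tilde\nu_t-\nu_t[K^N]}{\varphi}={}&\frac1N\sum_i\bigl(\varphi(X^i_t)-\ip{\nu_0P_{0,t}}{\varphi}\bigr)\\
&-\frac1N\sum_i\one_{\tau^i\le t}\bigl(\varphi(R^i_t)-P_{\tau^i,t}\varphi(0)\bigr).
\end{align*}
Given $W^0$, the terms of the first sum are independent and centred. The terms of the second sum are orthogonal. Indeed, the increments of $W^i$ after $\tau^i$ affect no killing time, and the $i$-th term is centred given all the other randomness. The expression therefore has $L^1$ norm at most $2\|\varphi\|_\infty N^{-1/2}$. This proves the first claim.

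For the second, fix $\gamma>0$. By Corollary \ref{cor:key}(ii), there is a $\delta$ such that $\Phi_h(\pi)$ is within $\gamma$ of $\int_0^h\E[F^\Lambda_\delta(S_u(\delta,U_\pi))]du$ for all $\pi$. As $F^\Lambda_\delta$ is Lipschitz on $(-\infty,1]$,
\[
|\Phi_h(\pi)-\Phi_h(\pi')|\le2\gamma+C_\delta\int_0^\infty|U_\pi(y)-U_{\pi'}(y)|\,w(y)\,dy .
\]
Here $w$ is the expected occupation density of $\delta+B$ up to time $h$, which is bounded and integrable. Apply the preceding estimates with $\varphi=\one_{[0,y]}$, and let $N\to\infty$ and then $\gamma\to0$.
\end{proof}

\begin{lemma}[One block]\label{lem:oneblock}
We have $\E[G_N(N\nu^N_t([0,\eps]))\mid\cG_s]\le C(t-s)^{\alpha-1}$ for $s<t$. Let $I$ be a $\cG_{t_k}$-measurable set of $aN\ge1$ particles alive at $t_k$, and put $\pi_I=N^{-1}\sum_{i\in I}\delta_{X^i_{t_k}}$. Then
\begin{align}
\E[\Delta_kA^N\mid\cG_{t_k}]&\le\Phi_h(\nu^N_{t_k})+o(1),\label{upper}\\
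\E[\Delta_kA^N\mid\cG_{t_k}]&\ge\Phi_h(\pi_I)-\frac{\bq}{a}\,\Phi_h(a\delta_0)\,\E[\Delta_kK^N\mid\cG_{t_k}]-o(1).\label{lower}
\end{align}
The errors are deterministic, do not depend on $I$, and vanish as $N\to\infty$ for fixed $h$.
\end{lemma}

\begin{proof}
Let $s$ be a stopping time and $I$ any $\cG_s$-measurable set of $aN$ particles. Let $\pi$ be $N^{-1}$ times their counting measure at time $s$. Write $n_t$ for the number of them in the layer at time $t$, whether alive or not.

Given $\cG_s$ and $W^0$, the events $\{X^i_{s+u}\le\eps\}$ are independent, with probabilities at most $P_{s,s+u}(0,[0,\eps])$. Lemma \ref{lem:poisson} and \eqref{dual} give, for $i\in I$,
\begin{gather}
\bigl|\E[G_N(n_{s+u})\mid\cG_s]-\E[F_N(S_u(\eps,U))]\big|_{U=U_\pi}\bigr|\le e_N(u),\label{P1}\\
\E\bigl[\one_{X^i_{s+u}\le\eps}\,r_N(n_{s+u}-1)\mid\cG_s\bigr]\le a^{-1}\E[F_N(aS_u(\eps,1))]+e_N(u),\label{P2}
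\end{gather}
where $e_N(u)=C\,\E[(S(x)+1/N)F_N(S(x))]$ and $x=\eps/\sqrt u$.

Corollary \ref{cor:key}(i) gives $e_N(u)\le Cu^{\alpha-1}$. Since $F_N(m)/m^{\bq}$ is nonincreasing, Chebyshev's association inequality under $\Q^{\bq}_x$ gives
\[
\E[S(x)F_N(S(x))]\le\frac{Z_{\bq+1}(x)}{Z_{\bq}(x)}\,\E[F_N(S(x))].
\]
As $\zeta(\bq+1)>\zeta(\bq)$, dominated convergence shows that $\int_0^Te_N(u)du\to0$.

The function $G_N$ is nondecreasing. So \eqref{P1}, with $I$ the set of living particles, proves the first assertion. Together with Corollary \ref{cor:key}(ii), it also proves \eqref{upper}.

Assumption \ref{ass:rates} implies $G_N(j)-G_N(j-1)\le\bq\,r_N(j-1)/N$. Hence, for $I$ as in the statement and $t\ge t_k$,
\[
G_N\bigl(N\nu^N_t([0,\eps])\bigr)\ge G_N(n_t)-\frac{\bq}{N}\sum_{i\in I}\one_{\tau^i\le t}\,\one_{X^i_t\le\eps}\,r_N(n_t-1).
\]
Integrate over the block. Apply \eqref{P1} at $t_k$ to the first term, and \eqref{P2} at $\tau^i$ to the $i$-th summand. By Corollary \ref{cor:key}(ii), the right side of \eqref{P2} has integral at most $a^{-1}(\Phi_h(a\delta_0)+o(1))$ over $[0,h]$. The number of deaths in $I$ during the block is at most $N\min(a,\Delta_kK^N)$. This gives \eqref{lower}.
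\end{proof}

\begin{proposition}\label{prop:consist}
We have $\|A^N-A(K^N)\|\to0$.
\end{proposition}

\begin{proof}
Use Lemma \ref{lem:oneblock} with $I$ the set of all living particles. Note that $a^{-1}\Phi_h(a\delta_0)\le\Phi_h(\delta_0)\le Ch^\alpha$ and $\sum_k\Delta_kK^N\le1$. With Lemma \ref{lem:block}, this gives
\[
\limsup_{N\to\infty}\|A^N-\Sigma^h(\nu^N)\|\le Ch^{\alpha/2}.
\]
By Lemma \ref{lem:lln} we may replace $\nu^N$ by $\nu[K^N]$ here. Now apply Proposition \ref{prop:trace} and let $h\to0$.
\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{prop:conv}
If $\|K^N-A^N\|\to0$, then $\nu^N$ converges to a $\Lambda$-solution.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:consist}, $\|K^N-A(K^N)\|\to0$. By Proposition \ref{prop:stab}, $(K^N)$ is Cauchy and its limit satisfies $K=A(K)$. In particular $K$ is continuous.

Let $\varphi$ be bounded and Lipschitz. As $s\mapsto P_{s,t}\varphi(0)$ is continuous, Lemma \ref{lem:lln} gives $\ip{\nu^N_t}{\varphi}\to\ip{\nu_t[K]}{\varphi}$ in probability for each $t$. The convergence is uniform in $t$, by the equicontinuity estimate
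\begin{equation}\label{equi}
|\ip{\nu^N_t-\nu^N_s}{\varphi}|\le\frac{\operatorname{Lip}(\varphi)}N\sum_i|X^i_t-X^i_s|+\|\varphi\|_\infty|K^N_t-K^N_s| .
\end{equation}
Thus $\nu[K]$ is nonnegative, and by Lemma \ref{lem:duhamel} it is a $\Lambda$-solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Given $\Lambda$, kill at the rates
\begin{equation}\label{rLambda}
r^\Lambda_N(j)=\int\frac{(j/N)^{q-1}}{Z_q(\eps_N)}\,\Lambda(dq),\qquad 0^0=1,
\end{equation}
which satisfy Assumption \ref{ass:rates}. For a fixed width $\eps$, the law of large numbers gives $F_N\to F^\Lambda_\eps$ uniformly on $[0,1]$. A diagonal choice of $\eps_N\to0$ therefore gives $\bar F_N(a)\to\int a^q\Lambda(dq)$. Proposition \ref{prop:conv} then yields a solution.

Repeat the construction with the same $W^0$ and independent copies of the other inputs. The two solutions coincide, by pathwise uniqueness. Up to time $t$ they are also conditionally independent given $(W^0_s)_{s\le t}$. Hence the solution is adapted to $W^0$.
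\end{proof}

\section{Absorption and elastic killing as limiting cases}

\begin{proposition}[Absorption]\label{prop:abs}
In the setting of Section \ref{sec:conv}, suppose that $\Lambda\ne0$ and $\E[A^N_T]\to0$. Then $\nu^N\to\nu^\infty$.
\end{proposition}

\begin{proof}
Let $I$ be the set of living particles in $[0,\sqrt h]$ at time $t_k$, and let $a_k=|I|/N$. Restrict the integral defining $\Phi_h(\pi_I)$ to $u\in[h/4,h]$. By \eqref{phi}, and by \eqref{etabounds} with $z=2$, we get $\Phi_h(\pi_I)\ge c\,\Phi_h(a_k\delta_0)$, where $c$ does not depend on $h$. Also $\Phi_h(a_k\delta_0)\ge a_k^{\bq}\Phi_h(\delta_0)$, and $\Phi_h(\delta_0)>0$. So \eqref{lower} shows that either
\[
a_k\le\frac{2\bq}{c}\,\E[\Delta_kK^N\mid\cG_{t_k}]\qquad\text{or}\qquad
\frac c2\,a_k^{\bq}\,\Phi_h(\delta_0)\le\E[\Delta_kA^N\mid\cG_{t_k}]+o(1).
\]
Since $\E[A^N_T]\to0$ and $K^N_T\le1$, we have $\limsup_N\sum_k\E[a_k]\le C$. By exchangeability,
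\begin{equation}\label{visits}
\limsup_{N\to\infty}\E\,\#\{k<n:t_k<\tau^1,\ X^1_{t_k}\le\sqrt h\}\le C\qquad\text{for every }h .
\end{equation}

Fix $\gamma>0$. After time $\theta$, the path $X^1$ is a reflected Brownian motion started at zero. Count the intervals $[\theta+jh,\theta+(j+1)h)$ inside $[\theta,\theta+\gamma]$ on which it stays below $\sqrt h$. By scaling and recurrence, this number tends to infinity in probability as $h\to0$, and its law does not depend on $N$. On the event $\{\theta+\gamma<\tau^1\wedge T\}$, each of these intervals contains a grid point counted in \eqref{visits}. Markov's inequality therefore gives $\PP(\theta+\gamma<\tau^1\wedge T)\to0$.

On the other hand, $\tau^1$ is at least the hitting time of $[0,\eps_N]$, which tends to $\theta$. As the law of $\theta$ has no atoms, $\PP(\one_{t<\tau^1}\ne\one_{t<\theta})\to0$ for each $t\le T$. The conditional law of large numbers now gives $\ip{\nu^N_t}{\varphi}\to\ip{\nu^\infty_t}{\varphi}$ in probability.

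The loss $K^\infty$ of $\nu^\infty$ is continuous. Indeed, the expected sum of its squared jumps is at most the probability that two particles first hit zero together. This is zero, since planar Brownian motion does not hit points. By monotonicity, $\|K^N-K^\infty\|\to0$, and \eqref{equi} gives uniformity in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
We have $a^{\bq}\bar F_N(1)\le\bar F_N(a)\le a\bar F_N(1)$, and $\bar F_N$ is Lipschitz with constant $\bq\bar F_N(1)$. So every subsequence has a further subsequence along which $\bar F_N$ either has a finite limit everywhere or tends to infinity everywhere.

In the first case, Corollary \ref{cor:key}(ii) provides $\Lambda$, and Proposition \ref{prop:conv} gives $\nu^N\to\nu^\Lambda$. In the second, take $r_N/\bar F_N(1)$ as reference rates. Along further subsequences their effective reactions converge, with a limiting measure of mass one. Moreover $\E[A^N_T]=\E[K^N_T]/\bar F_N(1)\to0$. So $\nu^N\to\nu^\infty$, by Proposition \ref{prop:abs}. Every $\Lambda$ arises from \eqref{rLambda}.

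It remains to show that the limits are distinct, which also proves the `only if' statement. Write $K^\Lambda$ for the loss of $\nu^\Lambda$. Given $\Lambda$ and some $\Lambda''\ne0$, choose one sequence $\eps_N$ for which \eqref{rLambda} works for both.

First, $K^\Lambda\ne K^\infty$. This is clear if $\Lambda=0$. Otherwise, kill at the rates $Nr^\Lambda_N$ and use $r^\Lambda_N$ as reference rates. Then $\|A^N\|\to0$ and $\|K^N-K^\infty\|\to0$. Propositions \ref{prop:stab} and \ref{prop:consist} give $A^\Lambda(K^\infty)=0$. Since $K^\infty$ does not vanish, it does not solve $K=A^\Lambda(K)$.

Second, $A^{\Lambda''}(K^\Lambda)$ is not the zero process. If it were, we could kill at the rates $r^\Lambda_N$ with reference rates $r^{\Lambda''}_N$ and obtain $\E[A^N_T]\to0$. Proposition \ref{prop:abs} would then give $K^\Lambda=K^\infty$.

Finally, suppose that $K^\Lambda=K^{\Lambda'}=K$, and let $\Lambda-\Lambda'=\Lambda_+-\Lambda_-$ be the Jordan decomposition. By additivity, $A^{\Lambda_+}(K)=A^{\Lambda_-}(K)$. These measures are mutually singular by Theorem \ref{thm:trace}, so both vanish. By the previous paragraph, $\Lambda_+=\Lambda_-=0$.
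\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $v_t=\nu^N_t([0,\eps])/\eps$. For $q\le1$, conditional Jensen's inequality and \eqref{dual} give
\[
\E[v_t^q]\le\eps^{-q}Z_q(\eps/\sqrt t)\le C\eps^{\zeta(q)-q}\,t^{-\zeta(q)/2}.
\]
So $\E\int_0^Tv_t\,dt$ is bounded, while $\E\int_0^T\sqrt{v_t}\,dt\to0$.

Suppose $\kappa<\infty$. For every $\gamma>0$ we have
\[
|f(v)-\kappa v/2|\le\gamma(1+v)+C_\gamma\sqrt v .
\]
Hence $\E\int_0^T|f(v_t)-\kappa v_t/2|\,dt\to0$. Also $\|K^N-\int_0^\cdot f(v_t)dt\|\le2N^{-1/2}$. Thus Proposition \ref{prop:conv} applies with the constant reference rate $\kappa/(2\eps)$, for which $\Lambda=(\kappa/\sqrt{2\pi})\,\delta_1$.

By It\^o's formula, the elastic solution satisfies \eqref{weak} with $K_t=1-\E[e^{-\kappa L^1_t}\mid W^0]$. The occupation formula for local time gives
\[
\frac\kappa{2\delta}\int_0^te^{-\kappa L^1_s}\one_{X^1_s\le\delta}\,ds\longrightarrow1-e^{-\kappa L^1_t}\quad\text{in }L^1 .
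\]
Conditioning on $W^0$ shows that it satisfies \eqref{BC} for this $\Lambda$. By uniqueness, it is the limit.

If $\kappa=\infty$, then $v\le\gamma f(v)+C_\gamma\sqrt v$ for every $\gamma>0$. Since $\E\int_0^Tf(v_t)dt=\E[K^N_T]\le1$, we get $\E\int_0^Tv_t\,dt\to0$. Proposition \ref{prop:abs}, with the constant reference rate $1/\eps$, completes the proof.
\end{proof}

\appendix
\section{Appendix: Poisson approximation of the killing rate}

\begin{lemma}\label{lem:poisson}
Let $r$ satisfy Assumption \ref{ass:rates} and put $g(m)=\E[r(\Pi_{Nm})]$. Then $m\mapsto mg(m)$, extended by zero to negative $m$, belongs to $\cR$. Let $b_1,\dots,b_N$ be independent Bernoulli variables with means $p_j\le p\le1$, and let $m=N^{-1}\sum_jp_j$. Then, for each $i$,
\[
\Bigl|\E\Bigl[r\Bigl(\sum_{j\ne i}b_j\Bigr)\Bigr]-g(m)\Bigr|\le C\,(p+1/N)\,g(p),
\]
where $C$ depends only on $\bq$.
\end{lemma}

\begin{proof}
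The assumption forces $r$ to grow at most polynomially. With $\Pi=\Pi_{Nm}$,
\[
mg'(m)=\E\bigl[\Pi\,(r(\Pi)-r(\Pi-1))\bigr]\in[0,(\bq-1)g(m)].
\]
This proves the first claim. It also gives
\begin{equation}\label{shift}
\E[r(\Pi_{Nm}+1)]=g(m)+g'(m)/N\le\Bigl(1+\frac{\bq}{Nm}\Bigr)g(m).
\end{equation}

If $p>1/2$, then $r(N)\le2g(1)\le2^{\bq}g(p)$, and the bound is immediate. It is also clear if $m=0$. Otherwise, write $b_j=\Pi^j\wedge1$, where the $\Pi^j$ are independent Poisson variables with means $p'_j=-\log(1-p_j)\in[p_j,(1+p)p_j]$. Let $\Pi'=\sum_j\Pi^j$ and $M=\E[\Pi']$. Then
\[
0\le\E[r(\Pi')]-g(m)\le Cp\,g(p).
\]

Put $d=\Pi'-\sum_{j\ne i}b_j$. Given $\Pi'=n\ge1$, the $n$ points receive independent labels, each label having probability at most $2p/M$. The number $d$ is at most the number of points which have label $i$ or share a label with another point. Hence $\E[d/n\mid\Pi'=n]\le2pn/M$.

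We also have $r(n)-r(n-d)\le2\bq(d/n)r(n)$. This is trivial if $d\ge n/2$, and otherwise follows by summing the increments. Therefore
\[
0\le\E[r(\Pi')-r(\Pi'-d)]\le\frac{4\bq p}{M}\,\E[\Pi'r(\Pi')]=4\bq p\,\E[r(\Pi'+1)].
\]
Since $M\le2Np$, \eqref{shift} at the point $2p$ bounds the right side by $C(p+1/N)g(p)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Barbato} D. Barbato. FKG inequality for Brownian motion and stochastic differential equations. \emph{Electron. Commun. Probab.} 10 (2005).
\bibitem{Borell} C. Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12 (1974).
\bibitem{BN} K. Burdzy and D. Nualart. Brownian motion reflected on Brownian motion. \emph{Probab. Theory Related Fields} 122 (2002).
\bibitem{Bush} N. Bush, B. Hambly, H. Haworth, L. Jin and C. Reisinger. Stochastic evolution equations in portfolio credit modelling. \emph{SIAM J. Financial Math.} 2 (2011).
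\bibitem{CF} Z.-Q. Chen and W.-T. Fan. Systems of interacting diffusions with partial annihilation through membranes. \emph{Ann. Probab.} 45 (2017).
\bibitem{CS} M. Cule and R. Samworth. Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. \emph{Electron. J. Stat.} 4 (2010).
\bibitem{Dynkin} E. B. Dynkin. \emph{Markov Processes}, Vol. I. Springer, 1965.
\bibitem{FS} E. Fausti and A. S{\o}jmark. A free boundary problem for the mean-field limit of diffusing particles with nonlinear boundary reactivity. arXiv:2604.12797.
\bibitem{GH} M. Gerencs\'er and M. Hairer. Boundary renormalisation of SPDEs. \emph{Comm. Partial Differential Equations} 47 (2022).
\bibitem{HL} B. Hambly and S. Ledger. A stochastic McKean--Vlasov equation for absorbing diffusions on the half-line. \emph{Ann. Appl. Probab.} 27 (2017).
\bibitem{HMS} B. Hambly, J. Meier and A. S{\o}jmark. An SPDE with Robin-type boundary for a system of elastically killed diffusions on the positive half-line. arXiv:2210.09740.
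\bibitem{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10 (1980).
\bibitem{KimRyu} K.-H. Kim and J. Ryu. The Neumann problem for stochastic partial differential equations. arXiv:2610.24493.
\bibitem{Ledger} S. Ledger. Sharp regularity near an absorbing boundary for solutions to second order SPDEs in a half-line with constant coefficients. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 2 (2014).
\bibitem{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30 (2007).
\bibitem{MM} B. Mallein and P. Mi{\l}o\'s. Brownian motion and random walk above quenched random wall. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).
\bibitem{Spitzer} F. Spitzer. Some theorems concerning 2-dimensional Brownian motion. \emph{Trans. Amer. Math. Soc.} 87 (1958).
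\end{thebibliography}

\end{document}
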